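# Doubling a strand and the homotopy type of two-point configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the configuration space of two ordered points is a homotopy invariant of closed simply connected smooth manifolds. Levitt proved this in 1995 for 2-connected manifolds. We also answer a question of Longoni and Salvatore: for three-dimensional lens spaces, the homotopy type of this configuration space determines the homeomorphism type.

## 1. Introduction

For a closed manifold $M$, let $F(M)=\{(x,y)\in M\times M: x\ne y\}$. The homotopy invariance problem asks when the homotopy type of $M$ determines that of its configuration spaces. The main known results are these.

- Levitt [Le] proved that $F(M)$ is a homotopy invariant of 2-connected closed manifolds.
- Configuration spaces become homotopy invariant after looping [Le] or after enough suspensions [AK].
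- For simply connected $M$, the rational homotopy type of $F(M)$ is invariant in even dimensions [CB]. The real homotopy type is invariant for any number of points [CW, Id].
- Longoni and Salvatore [LS] showed that $F$ distinguishes the homotopy equivalent lens spaces $L(7,1)$ and $L(7,2)$.

The simply connected case has remained open; see [Id] and [Ka, §5]. For two points it is also the simply connected case of the question of simple homotopy invariance [LS, RS]. Highly connected manifolds are the subject of the recent preprint [HC]. Our main result settles the simply connected problem for two points, with no localization or stabilization.

**Theorem A.** *Let $f:M'\to M$ be a homotopy equivalence of closed simply connected smooth manifolds. There is a homotopy equivalence $F(M')\to F(M)$ covering $f\times f$ up to homotopy.*

The example of [LS] raised the question whether configuration spaces distinguish all lens spaces. Miller [Mi] and Evans-Lee and Saveliev [ES] obtained partial results using Massey products and Cheeger–Simons characters. We give a complete answer.

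**Theorem B.** *For three-dimensional lens spaces $L,L'$, the following are equivalent:*

1. *$L$ and $L'$ are homeomorphic;*
2. *$F(L)\simeq F(L')$;*
3. *the Whitehead Lie algebras $\pi_{\ge2}F(L)\otimes\mathbb Q$ and $\pi_{\ge2}F(L')\otimes\mathbb Q$ are isomorphic.*

We make no claim about three or more points.

**Method.** Massuyeau [Ma, §4] computes Turaev's self-intersection of a loop on a surface inside the two-point configuration space. He compares the doubled strand with two independent copies of the strand, and takes a Fox derivative with respect to the meridian of the diagonal.

A similar comparison applies to the Thom class of the diagonal. It gives a self-intersection invariant of $f$, which vanishes because it is divisible by every integer (§3). The Thom classes of $M$ and $M'$ then agree unstably (§4). A Fox derivative, evaluated on the space of doubled points, removes the last obstruction (§5). The proof of Theorem B (§6) is independent and rests on one doubling computation.

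The use of Hopf invariants to study diagonals comes from Klein [Kl2], and their relation to traces from Klein–Naef [KN] and Naef [Na]. The subdivision argument in §3 is modelled on the cyclotomic trace [BHM].

## 2. Set-up for Theorem A

Let $d=\dim M$. If $d\le3$, both manifolds are points or spheres, and $f$ is homotopic to a diffeomorphism. So assume $d\ge4$.

We work with spaces and spectra over a base in the homotopical sense: maps are replaced by fibrations and pushouts are homotopy pushouts. Equivariant spectra are genuine. Use $f$ to identify $M'$ and $M$ with one homotopy type $X$, and put
$$B=X\times X,\qquad A=\pi_2X.$$
Primes denote objects belonging to $M'$.

Let $P(x,y)$ be the space of paths from $x$ to $y$. For a family $Y$ of pointed spaces or spectra over $X$, its pushforward $\Delta_!Y$ along the diagonal has fibre $P(x,y)_+\wedge Y_x$. We write $\operatorname{Sec}$ for the spectrum of sections.

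Let $F$ be the compact manifold obtained by blowing up the diagonal of $M\times M$. Then $F\simeq F(M)$. Its boundary $\partial F$ is the sphere bundle of the tangent bundle $T$, the space of doubled points. Since $B$ is the pushout of $F\leftarrow\partial F\to X$, the fibrewise unreduced suspension of $F\to B$ is
$$B\cup_FB\simeq B\cup_XS^T=\Delta_!S^T=:E.\tag{1}$$
Here $S^T$ is the fibrewise one-point compactification of $T$.

The two poles give the base section $\infty$ of $E$ and the **Thom section** $\theta$. Away from the diagonal, $\theta=\infty$. At $(x,\exp_xv)$ with $v$ small, $\theta$ consists of the short geodesic and a rescaling of $v$.

### Duality

Put $\tau=\Sigma^\infty S^T$. Embed $M$ in $\mathbb R^n$ with normal bundle $\nu$. The collapse $S^n\to\operatorname{Th}(\nu)$ defines $c:\mathbb S\to\operatorname{colim}_X\tau^{-1}$.

**Fact 1** (Atiyah duality and uniqueness of the Spivak fibration; [Wa, Kl1, MS]). *For every family of spectra $\mathcal E$ over $X$, pairing with $c$ gives an equivalence*
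$$\textstyle\int:\operatorname{Sec}(X;\mathcal E)\to\operatorname{colim}_X(\mathcal E\wedge\tau^{-1}).$$
*The map $f$ is covered by an equivalence $(\tau',c')\simeq(\tau,c)$.*

Fix this identification. Integration over the second variable gives an equivalence
$$\operatorname{Sec}(B;\Delta_!\mathcal E)\simeq\operatorname{Hom}_X(\tau,\mathcal E).\tag{2}$$
Let $K=\Omega^\infty\operatorname{Sec}(B;\Delta_!\tau)$, and call its points **kernels**.

Under (2), $\theta$ goes to $\mathrm{id}_\tau$. Indeed, its image at $x$ is the collapse of $S^n$ onto a small ball around $x$. Translation and rescaling deform this to the identity, continuously in $x$.

The same holds for $\theta'$. Hence $\theta$ and $\theta'$ lie in one component $K_1$ of $K$, and $\pi_0K$ is free on $\theta$ over the stable cohomotopy ring $\pi^0(X)$. For every $\alpha\in K_1$, the map
$$\operatorname{Hom}_X(\tau,\mathcal E)\to\operatorname{Sec}(B;\Delta_!\mathcal E),\qquad u\mapsto(\Delta_!u)\circ\alpha,\tag{3}$$
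is a homotopy inverse of (2).

### The Hopf invariant

For a spectrum $Y$, let $Q(Y)=(Y\wedge Y)^{C_2}$ be the genuine fixed points of its smash square. Let $\varphi:Q(Y)\to Y$ be the geometric fixed point map. A point $y\in\Omega^\infty Y$ has a square $y\wedge y\in\Omega^\infty Q(Y)$, which lies over $y$.

Call a section $\delta$ of $\varphi$ a **doubling**. Define $\mathcal P(Y,\delta)$ to be the space of pairs consisting of a point $y\in\Omega^\infty Y$ and a path over $y$ from $\delta y$ to $y\wedge y$.

If $Y=\Sigma^\infty Y_0$, the diagonal of $Y_0$ is a doubling. It satisfies $\delta y=y\wedge y$ for $y\in Y_0$.

**Fact 2** (the metastable EHP sequence; [Mg, Cr, CR]). *If $Y_0$ is $(d-1)$-connected, the natural map $Y_0\to\mathcal P(\Sigma^\infty Y_0,\delta)$ is at least $(3d-3)$-connected.*

Here $\mathcal P$ is the fibre of the geometric Hopf invariant
$$\Omega^\infty\Sigma^\infty Y_0\to\Omega^\infty\Sigma^\infty(Y_0\wedge Y_0)_{hC_2},\qquad y\mapsto y\wedge y-\delta y.$$

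## 3. A self-intersection invariant and its vanishing

### Traces around polygons

For $N\ge1$, let $\Gamma_N$ be the polygon with vertices $0,\dots,2N-1$. Thus $\Gamma_1$ has two vertices and two edges. Orient each edge from its even endpoint to its odd endpoint.

The symmetry group $G_N$ of this oriented graph is generated by a rotation group $R\cong\mathbb Z/N$ and the reflection $s$ fixing the vertices $0$ and $N$. It acts freely on the edges.

The mapping space $X^{\Gamma_N}$ is the free loop space $LX$ with a $G_N$-action. Let $W_N$ be the Thom $G_N$-spectrum over it of
$$\bigwedge_{e}\tau_e\ \wedge\ \bigwedge_v\tau_v^{-1}.$$
Here $\tau_v$ is pulled back by evaluation at the vertex $v$, and $\tau_e$ by evaluation at the initial point of the edge $e$. Let $Z_N$ be the cofibre of the inclusion into $W_N$ of the part over the constant loops.

Given a kernel $\alpha$, place one copy of $\alpha$ on each edge and integrate over every vertex. This defines a map
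$$w_N:K\to\Omega^\infty W_N^{G_N}.$$
Explicitly, represent $\alpha$ by a continuous family of based maps
$$\alpha(x,y):S^k\to P(x,y)_+\wedge S^{T_x}\wedge S^k.$$
Then $w_N(\alpha)$ is represented by the $G_N$-map
$$\bigwedge_vS^n\wedge\bigwedge_eS^k\xrightarrow{\ \wedge c\ }\bigwedge_v\operatorname{Th}(\nu)\wedge\bigwedge_eS^k\xrightarrow{\ \wedge\alpha\ }\operatorname{Th}\Big(M^{\Gamma_N};\bigoplus_v\nu_v\oplus\bigoplus_e(T_e\oplus\mathbb R^k)\Big).$$

Performing the same operation on half of the polygon gives a new kernel,
$$\operatorname{conv}_N(\alpha)(x_0,x_N)=\int_{x_1,\dots,x_{N-1}}\alpha(x_0,x_1)\wedge\alpha(x_2,x_1)\wedge\alpha(x_2,x_3)\wedge\cdots.$$
In this formula the $N$ paths are concatenated, with every second one reversed. The $N$ factors $\tau$ and the $N-1$ factors $\tau^{-1}$ are transported along the resulting path to $x_0$, where they cancel to one factor $\tau$.

The reflection $s$ exchanges the two halves of the polygon. Concatenating and cancelling on both halves identifies $W_N$ with $W_1$, and $Z_N$ with $Z_1$, as $\langle s\rangle$-spectra. Regrouping the smash factors gives
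$$\operatorname{res}^{G_N}_{\langle s\rangle}w_N(\alpha)=w_1(\operatorname{conv}_N\alpha).\tag{4}$$

These formulas make sense for spherical fibrations in place of $T$ and $\nu$, and in families. Thus $w_N$, $\operatorname{conv}_N$ and the identification (4) are natural under equivalences of the triple $(X,\tau,c)$. In particular, Fact 1 identifies those of $M'$ with those of $M$.

### Small kernels

We now use the manifold structure. Give $M$ a Riemannian metric. Call a kernel, represented as above, **$\varepsilon$-small for $M$** if, in each value other than the base point, the path stays within distance $\varepsilon$ of its initial point.

**Lemma 1.** *For $\varepsilon$ below the injectivity radius, the inclusion of the $\varepsilon$-small kernels in $K$ is an equivalence.*

*Proof.* Straighten the paths to geodesics, in normal coordinates at their initial points. A small kernel then becomes a stable section of $S^T$ over the $\varepsilon$-disc bundle of $T$, trivial on the boundary. The space of these is $\Omega^\infty\operatorname{Hom}_X(\tau,\tau)$. Its map to $K$ is (3) with $\alpha=\theta$. ∎

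Sufficiently short loops deform equivariantly to constant loops: contract a loop linearly in $\mathbb R^n$ to its mean, and project back to $M$. So, for sufficiently small $\alpha$, the image of $w_N(\alpha)$ in $\Omega^\infty Z_N^{G_N}$ has a preferred null-homotopy.

If $\alpha$ is $\varepsilon$-small, then $\operatorname{conv}_N\alpha$ is $2N\varepsilon$-small. The preferred null-homotopies on the two sides of (4) agree, since they contract the same loops in the same way. For each $N$ we take $\varepsilon$ small enough for all of this, on both $M$ and $M'$.

Given $a\in\pi_0K$, choose a representative $\alpha$ that is small for $M$, a representative $\alpha'$ that is small for $M'$, and a path between them. Apply $w_N$ to the path, and close it up using the two preferred null-homotopies. This defines
$$\xi_N(a)\in\pi_1^{G_N}(Z_N).$$
By Lemma 1, the space of such choices maps to the component $a$ by an equivalence. So $\xi_N(a)$ is well defined.

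Applying $\operatorname{conv}_N$ to a choice for $a$ gives a choice for $\operatorname{conv}_Na$. By (4),
$$\operatorname{res}\xi_N(a)=\xi_1(\operatorname{conv}_Na)\quad\text{in }\Lambda:=\pi_1^{\langle s\rangle}(Z_1).\tag{5}$$

Multiplication by a class $u\in\pi^0(X)$, regarded as a function of the first variable, also preserves smallness for both manifolds. Hence
$$\xi_1(ua)=(u\wedge u)\,\xi_1(a),\tag{6}$$
where $u\wedge u$ acts by an equivariant self-map of $Z_1$.

**Lemma 2.** *The group $\Lambda$ is finitely generated, and restriction $\pi_1^{G_N}(Z_N)\to\Lambda$ has image in $N\Lambda$.*

*Proof.* Match each edge with the vertex preceding it in the cyclic order. This matching is $R$-equivariant and cancels all the factors $\tau^{\pm1}$. So, as an $R$-spectrum, $Z_N=\Sigma^\infty Y$ with $Y=LX/X$. The space $Y$ is connected, and $H_1(Y)=\pi_1(LX)=A$.

For $H\le R$, the fixed space $Y^H$ is another copy of $Y$, included by iterating loops $|H|$ times. On $H_1$, this inclusion is multiplication by $|H|$.

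The tom Dieck splitting [LMS] reads
$$\pi_*^R(\Sigma^\infty Y)=\bigoplus_{H\le R}\pi_*\big((\Sigma^\infty Y^H)_{h(R/H)}\big).$$
Thus $\pi_i^R(Z_N)=0$ for $i\le0$, and $\pi_1^R(Z_N)$ is generated by transfers from $H$ to $R$ of loops in $Y^H$. Rotations act trivially on $H_1(Y)$. The underlying class of the transfer of $a\in H_1(Y^H)=A$ is therefore $[R:H]\,|H|\,a=Na$. This proves
$$\operatorname{res}^R_1\pi_1^R(Z_N)\subset NA.\tag{7}$$

If a subgroup $H\le G_N$ contains a reflection, then $\Gamma_N/H$ is an interval. So $X\to(LX)^H$ is an equivalence, and the geometric $H$-fixed points of $Z_N$ vanish. Consequently $E(G_N/R)_+\wedge Z_N\to Z_N$ is an equivalence, and
$$Z_N^{G_N}\simeq(Z_N^R)_{h(G_N/R)}.$$
By the connectivity just proved, the transfer $\pi_1^R(Z_N)\to\pi_1^{G_N}(Z_N)$ is onto.

For $N=1$, this shows that $\Lambda$ is a quotient of the finitely generated group $A$. For general $N$, the double coset formula gives
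$$\operatorname{res}^{G_N}_{\langle s\rangle}\operatorname{tr}_R^{G_N}=\operatorname{tr}_1^{\langle s\rangle}\operatorname{res}^R_1.$$
Together with (7), this proves the second assertion. ∎

**Proposition 3.** $\xi_1(\theta)=0$.

*Proof.* Write $\operatorname{conv}_N\theta=u\theta$ in $\pi_0K$, with $u\in\pi^0(X)$. We compute the degree of $u$ at $x_0$ by also integrating over $x_N$. In local coordinates it is, up to sign, the degree of the affine isomorphism
$$(x_1,\dots,x_N)\mapsto(x_1-x_0,\ x_1-x_2,\ x_3-x_2,\ \dots).$$
So $u$ has degree $\pm1$ and is a unit. By (5), (6) and Lemma 2,
$$\xi_1(\theta)=(u^{-1}\wedge u^{-1})\operatorname{res}\xi_N(\theta)\in N\Lambda.$$
This holds for every $N$, and $\Lambda$ is finitely generated. ∎

## 4. The Thom sections agree unstably

**Proposition 4.** *There is a pointed fibre homotopy equivalence $\psi:S^{T'}\to S^T$ such that $(\Delta_!\psi)\theta'$ and $\theta$ are homotopic as sections of the family of spaces $E$.*

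*Proof.* A fibrewise doubling $\delta$ of $\tau$ induces a doubling
$$\delta_E:\Delta_!\tau\to\Delta_!Q(\tau)\to Q(\Delta_!\tau),$$
where the second map repeats the path. Let $\mathcal D$ be the space of triples consisting of

- a kernel $\alpha\in K_1$,
- a doubling $\delta$ of $\tau$,
- a path over $\alpha$ from $\delta_E\alpha$ to $\alpha\wedge\alpha$.

The manifold $M$ gives a point of $\mathcal D$: take $\theta$, the diagonal $\delta$ of $S^T$, and the constant path. So does $M'$. We first show that these two points lie in one component.

For fixed $\alpha$, composition with $\alpha$ gives a commutative square
$$\begin{array}{ccc}
\operatorname{Hom}_X(\tau,Q\tau)&\longrightarrow&\operatorname{Sec}(B;Q\Delta_!\tau)\\
\downarrow\varphi&&\downarrow\varphi\\
\operatorname{Hom}_X(\tau,\tau)&\longrightarrow&\operatorname{Sec}(B;\Delta_!\tau).
\end{array}$$
The bottom map is an equivalence by (3). So the fibre of $\mathcal D$ over $\alpha$ is the space of lifts of $\alpha\wedge\alpha$ along the top map.

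By (3) again, the top map is equivalent to
$$\operatorname{Sec}(B;\Delta_!Q\tau)\to\operatorname{Sec}(B;Q\Delta_!\tau).$$
Integrate over $B$, using Fact 1 in both variables and the fact that genuine fixed points commute with colimits. The target becomes $W_1^{\langle s\rangle}$, and $\alpha\wedge\alpha$ becomes $w_1(\alpha)$. The source becomes the fixed points of the part of $W_1$ over pairs of equal paths. These pairs deform to the constant loops, so the cofibre is $Z_1^{\langle s\rangle}$.

Hence $\mathcal D$ is the homotopy fibre of
$$w_1:K_1\to\Omega^\infty Z_1^{\langle s\rangle}.$$
The point given by $M$ is $\theta$ with its preferred null-homotopy. Indeed, $\theta\wedge\theta$ lies over pairs of equal short geodesics, and the equivariant contraction of §3 keeps the two paths equal. The same holds for $M'$. By Proposition 3, the two points are joined by a path in $\mathcal D$.

This path identifies $\delta'$ with $\delta$. It therefore gives equivalences
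$$\mathcal P(\tau,\delta')\simeq\mathcal P(\tau,\delta),\qquad\mathcal P(\Delta_!\tau,\delta'_E)\simeq\mathcal P(\Delta_!\tau,\delta_E).$$
They are compatible with the natural maps $\Delta_!\mathcal P(\tau,\delta)\to\mathcal P(\Delta_!\tau,\delta_E)$, and the second carries the section $\theta'$ to $\theta$ up to homotopy.

The total space of $S^{T'}$ has dimension $2d\le3d-3$. By Fact 2, the pointed fibrewise map
$$S^{T'}\to\mathcal P(\tau,\delta')\simeq\mathcal P(\tau,\delta)$$
lifts to a map $\psi:S^{T'}\to S^T$. Stably $\psi$ is the identity of $\tau$, so it is a fibre homotopy equivalence.

By compatibility, $(\Delta_!\psi)\theta'$ and $\theta$ become homotopic in $\mathcal P(\Delta_!\tau,\delta_E)$. The fibres of $E$ are $(d-1)$-connected, and $\dim(B\times I)=2d+1\le3d-3$. Fact 2 lifts this homotopy to $E$. ∎

## 5. Proof of Theorem A

Choose $\psi$ as in Proposition 4, and a homotopy $h$ from $(\Delta_!\psi)\theta'$ to $\theta$.

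Let $J\to B$ have as its fibre $J_b$ the space of paths in $E_b$ from $\infty$ to $\theta(b)$. By (1), the suspension lines give a map $F\to J$, which we regard as an inclusion. Define $g:F'\to J$ by taking a suspension line of $E'$, applying $\Delta_!\psi$, and then following $h$.

It suffices to deform $g$ into $F$ over $B$. To see this, let $\Phi$ and $\Phi'$ be the homotopy fibres of $F$ and $F'$ over $B$. They are $(d-2)$-connected by general position, hence simply connected. Evaluating paths shows that the suspension of the resulting map $\Phi'\to\Phi$ is homotopic to the equivalence induced by $\psi$. So $\Phi'\to\Phi$ is an equivalence, and so is $F'\to F$.

### The only obstruction

By (1), $\Sigma\Phi\simeq\Omega X_+\wedge S^d$. Thus
$$H_{d-1}(\Phi)=\mathbb Zt,\qquad H_d(\Phi)=\{t_a:a\in A\}\cong A,$$
where $t$ is the meridian of the diagonal.

Choosing a point of $\Phi$ identifies $(J_b,\Phi)$ with $(\Omega\Sigma\Phi,\Phi)$. By the James splitting, its homology vanishes below degree $2d-2$. In terms of Pontryagin products,
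$$H_{2d-2}(J_b,\Phi)=\mathbb Z\,t\cdot t,\qquad H_{2d-1}(J_b,\Phi)=\{t_a\cdot t+t\cdot t_{a'}\}\cong A\oplus A.\tag{8}$$

The pair $(B,X)$ is 1-connected, with $H_2(B,X)=A$. Poincaré duality gives $H^i(F')\cong H_{2d-i}(B,X)$ with any coefficients. So there is a single obstruction to deforming $g$ into $F$. It is
$$g^*\iota\in H^{2d-2}(F';\mathbb Z)\cong A,$$
where $\iota$ generates $H^{2d-2}(J,F;\mathbb Z)$. Call this element $\kappa\in A$.

Let $J_\Delta$ and $F_\Delta$ be the restrictions of the two fibrations to the diagonal. The relative Serre spectral sequence gives
$$H_{2d}(J,F\cup J_\Delta)=H_2(B,X)\otimes H_{2d-2}(J_b,\Phi)=A.$$
This isomorphism is evaluation on the product of $\iota$ with the fundamental class in $H^2(B,X;A)$. Hence $g_*[F',\partial F']=\pm\kappa$.

### Detecting the obstruction on the boundary

A sphere $(a_1,a_2)\in\pi_2B$ acts on the homology of the fibres, raising degree by one, through its clutching map. It moves the two ends of a path, so it sends $t$ to $\pm t_a$ with $a=a_1-a_2$.

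The sphere lifts to $F$, so its clutching map on $\Phi$ may be taken to be based. It then acts on $H_*(\Omega\Sigma\Phi)$ as a derivation:
$$t\cdot t\longmapsto\pm t_a\cdot t\pm t\cdot t_a.\tag{9}$$

For diagonal spheres, (9) is zero. Since also $H_1(X)=0$, the Serre spectral sequence over $X$ identifies $H_{2d-1}(J_\Delta,F_\Delta)$ with the second group in (8).

The boundary map
$$H_{2d}(J,F\cup J_\Delta)\to H_{2d-1}(J_\Delta,F_\Delta)$$
is given by (9) for the spheres $(a,0)$. Therefore
$$g_*[\partial F']=\pm t_\kappa\cdot t\pm t\cdot t_\kappa.$$
Let $\partial/\partial t$ be the Fox derivative that removes a final letter $t$. On (8) it is $t_a\cdot t+t\cdot t_{a'}\mapsto t_a$. We have shown that
$$\frac{\partial}{\partial t}\,g_*[\partial F']=\pm t_\kappa.\tag{10}$$

### Computing on doubled points

Over the diagonal, $E$ contains $S^T$ as the part with constant paths. Forgetting the path is a retraction $\rho$ onto $S^T$. The pair of fibres $(\Omega X_+\wedge S^d,S^d)$ is $d$-connected.

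The restriction of $h$ to the diagonal begins and ends in $S^T$. The complement of an open $d$-disc in $M'$ has homotopy dimension at most $d-1$. We may therefore deform $h$, keeping its ends fixed, so that it lies in $S^T$ outside this disc. Define $g_0:\partial F'\to J_\Delta$ in the same way as $g$, using $\rho h$ in place of $h$.

The suspension line of a doubled point is a ray in $S^{T'}$. So $g_0$ lands in the space $J_0$ of fibrewise paths in $S^T$ from $\infty$ to $0$. The pair $(J_0,\partial F)$ has fibre $(\Omega S^d,S^{d-1})$. Its Serre spectral sequence gives $H_{2d-1}(J_0,\partial F)=0$. Hence $(g_0)_*[\partial F']=0$ in $H_{2d-1}(J_\Delta,F_\Delta)$.

The maps $g$ and $g_0$ agree outside the part of $\partial F'$ over the disc. Trivialize the fibrations over the disc, and glue the two restrictions together. The difference of the two homology classes is then represented by a map
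$$S^{d-1}\times S^d\to J_b,\qquad(v,z)\mapsto m(v)\cdot y(z).$$
Here $m(v)$ is the image under $\psi$ of the ray through $v$, and $y$ is the family of paths formed by $h$ and $\rho h$.

This class is a Pontryagin product of a class of degree $d-1$ followed by a class of degree $d$. So it has the form $t\cdot t_{a'}$, and its Fox derivative is zero. By (10), $\kappa=0$. This proves Theorem A. ∎

## 6. Proof of Theorem B

Only (3) ⇒ (1) needs proof. Write $L=L(p,q)$, where $g\in\mathbb Z/p$ acts on $S^3\subset\mathbb C^2$ by $(\zeta^g,\zeta^{qg})$ and $\zeta=e^{2\pi i/p}$.

For a nonempty subset $I\subset\mathbb Z/p$, put
$$Y_I=\{(x,y)\in S^3\times S^3:y\ne gx\text{ for all }g\in I\}.$$
The universal cover of $F(L)$ is $Y_{\mathbb Z/p}$. The first projection makes $Y_I$ a bundle over $S^3$ with a section. Its fibre is a 3-sphere with $|I|$ punctures.

So $\mathfrak g_I=\pi_*(Y_I)\otimes\mathbb Q$ consists of the free graded Lie algebra on
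$$V_I=\pi_2(Y_I)\otimes\mathbb Q=\Big(\bigoplus_{g\in I}\mathbb Qt_g\Big)\Big/\Big(\sum_gt_g\Big)$$
and one further generator in $\pi_3$. It is the quotient of $\mathfrak g=\mathfrak g_{\mathbb Z/p}$ by the ideal generated by the meridians $t_g$ with $g\notin I$.

Call $v\in V_I$ **flat** if $[z,v]=0$ for some $z\in\pi_3(Y_I)\otimes\mathbb Q$ outside $[V_I,V_I]$. Flatness is intrinsic to the Lie algebra and passes from $\mathfrak g$ to $\mathfrak g_I$. Each $t_g$ is flat, because a tubular neighbourhood of the graph of $g$ has boundary $S^3\times S^2$.

The two coordinates arrange $\mathbb Z/p$ in two unoriented cycles. The cycle $C_1$ has steps $\pm1$, and $C_2$ has steps $\pm r$, where $rq\equiv1\pmod p$. On a four-element subset, the induced cycles either agree or share exactly two edges, which are disjoint.

**Lemma 5.** *If the cycles induced on $I$ agree, every vector of $V_I$ is flat. Suppose instead that $I=\{a,b,c,e\}$ and that they share only the edges $ab$ and $ce$. Then $t_a+t_b$ is flat, while $\sum\lambda_gt_g$ is not flat if $\lambda_a\ne\lambda_b$ and $\lambda_c\ne\lambda_e$.*

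*Proof.* The bundle $Y_I$ is unchanged if we move the points of $I$ in the torus $S^1\times S^1$ while keeping both cyclic orders.

Identify $S^3$ with the unit quaternions. The diagonal circle of the torus acts by left multiplication, and the antidiagonal circle acts by right multiplication. If the cycles agree, move $I$ into one of these circles. Then $Y_I$ is a product, and every vector is flat.

In the second case, after conjugating the second coordinate if necessary, move $a,c,e$ into the diagonal circle. The point $b$ can be moved close to $a$, on opposite sides of it in the two coordinates. So $b$ is a double of $a$:
$$bx=ax\exp(i\epsilon)\qquad\text{for a small }\epsilon\ne0.$$
In the fibre coordinate $yx^{-1}$, the punctures $a,c,e$ are fixed, and $b$ is at $ax\exp(i\epsilon)x^{-1}$.

Take a small round ball about $a$ containing this moving puncture. Its boundary represents $\ell=t_a+t_b$. Outside the ball, the bundle is a product. Inside, it is a product by the coordinates $(x,w)\mapsto axwx^{-1}$. On the boundary sphere, the two product sections differ by the Hopf map $x\mapsto xwx^{-1}$. Their classes therefore satisfy
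$$z_{\rm in}=z_{\rm out}\pm\tfrac12[\ell,\ell],\qquad[z_{\rm in},t_a]=[z_{\rm in},t_b]=[z_{\rm out},t_c]=[z_{\rm out},t_e]=0.$$
In particular, $\ell=-t_c-t_e$ is flat.

Let $v=\sum\lambda_gt_g$ with $\lambda_a\ne\lambda_b$ and $\lambda_c\ne\lambda_e$, and put $v_1=\lambda_at_a+\lambda_bt_b$. Then $\ell,v_1,v$ is a basis of $V_I$. For $z\in z_{\rm out}+[V_I,V_I]$, we have
$$[z,v]\equiv\pm\tfrac12[[\ell,\ell],v_1]$$
modulo the ideal generated by $v$ in the free Lie algebra on $V_I$. The right side is nonzero in the free Lie algebra on $\ell,v_1$. So $v$ is not flat. ∎

For four distinct points, call $(ab,ce)$ **concordant** if the chords $ab$ and $ce$ cross in both cycles or in neither. By Lemma 5,
$$(ab,ce)\text{ is concordant}\iff t_a+t_b\text{ is flat in }\mathfrak g_{\{a,b,c,e\}}.\tag{11}$$
Call $U\subset\mathbb Z/p$ a **split** if $2\le|U|\le p-2$ and $(ab,ce)$ is concordant whenever $a,b\in U$ and $c,e\notin U$.

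**Lemma 6.** *If $q\not\equiv\pm1$, there are no splits, and the flat vectors of $\mathfrak g$ are exactly the multiples of the individual $t_g$.*

*Proof.* Here $p\ge5$. The two cycles have no common interval $H$ with $2\le|H|\le p-2$. Indeed, for such an interval of $C_2$, the set $(H+r)\setminus H$ has one element. For such an interval of $C_1$, it has at least two.

Suppose $U$ is a split. Two points outside $U$ lie in the same gap of $U$ exactly when no chord of $U$ separates them. So the gaps are the same in both cycles, and they must be single points.

The complement of $U$ is also a split, so both cycles alternate between $U$ and its complement. The neighbours of $c\notin U$ are then the unique pair in $U$ whose chord separates $c$ from all other points outside $U$. Hence $C_1=C_2$, a contradiction.

Now let $\sum\lambda_gt_g$ be flat, and suppose that it is not a multiple of any $t_g$. Then some union $U$ of level sets of $\lambda$ has size between $2$ and $p-2$. Take $a,b\in U$ and $c,e\notin U$. If $(ab,ce)$ were not concordant, both common edges of the induced cycles would join $U$ to its complement. Lemma 5 would then contradict flatness. So $U$ is a split, which is impossible. ∎

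**Lemma 7.** *If $q\not\equiv\pm1$, the concordance relation determines the unordered pair $\{C_1,C_2\}$.*

*Proof.* Orient both cycles and cut them at any point $o$. This gives linear orders $<_1,<_2$ on the other points. Let $\mathcal G$ be the graph joining the pairs on which these orders agree.

The pair $(ab,oc)$ is concordant exactly when $c$ is joined to both or neither of $a,b$. So concordance determines $\mathcal G$ up to complementation.

A *module* of a graph is a vertex set $U$ such that every other vertex is joined to all of $U$ or to none of it. If $(ab,oc)$ and $(ab,oe)$ are concordant, then so is $(ab,ce)$. Thus a proper module with at least two vertices would be a split. By Lemma 6, neither $\mathcal G$ nor its complement has one.

Gallai's theorem [Ga] says that a graph with no such module has at most two transitive orientations, which are opposite to each other. Now $<_1\cap<_2$ orients $\mathcal G$ transitively, and $<_1\cap>_2$ orients its complement transitively. The four ways to combine transitive orientations of the two graphs give exactly $<_1$, $<_2$ and their reverses. ∎

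Finally, suppose that $\mathfrak g$ is isomorphic to the Lie algebra $\mathfrak g'$ of $L'=L(p',q')$. Comparing the dimensions of $\pi_2\otimes\mathbb Q$ gives $p=p'$. By Lemmas 5 and 6, every vector is flat exactly when $q\equiv\pm1$. In that case $q'\equiv\pm1$ too, and we are done.

Otherwise, by Lemma 6, the isomorphism matches the lines $\mathbb Qt_g$ with the lines $\mathbb Qt'_{\beta(g)}$, for a bijection $\beta$ of $\mathbb Z/p$. The relation $\sum t_g=0$ forces the scalars to be equal. By (11), $\beta$ preserves concordance. By Lemma 7, it carries $\{C_1,C_2\}$ to $\{C_1',C_2'\}$.

If $\beta(C_1)=C_1'$, then $\beta(x)=\pm x+k$, so $r'\equiv\pm r$. If $\beta(C_1)=C_2'$, then $\beta(x)=\pm r'x+k$, so $rr'\equiv\pm1$. In both cases $q'\equiv\pm q^{\pm1}\pmod p$, and $L'$ is homeomorphic to $L$. ∎
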